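\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bL}{\mathbb L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}

\title{Higher $\rho$-invariants and Wall realization by fibre bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact oriented manifold with fundamental group $\pi$ whose dimension exceeds an absolute constant. We show that every family of surgery obstructions over $\Z\pi$ has a multiple which is realized by a smooth fibre bundle with fibre $M$. The base may have any dimension; the classical results require the concordance stable range. Over a sphere of dimension greater than $2\dim M$ it follows that the Pontryagin classes are the only rational obstruction to turning a homotopically trivialized block bundle into a fibre bundle.

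For finite $\pi$ and odd $\dim M$ we deduce that the higher $\rho$-invariants defined by the $\eta$-forms of the signature operator are algebraically independent. Whenever $\pi$ has torsion, the map $\Diff(M)\to\Homeo(M)$ is non-trivial on infinitely many rational homotopy groups. The proof uses Euclidean bundles with exotic Pontryagin classes as a fibrewise substitute for the periodicity of surgery.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main results}

\subsubsection{}
In \cite[Section 5.10]{BS} Bunke and Schick twist a family of Dirac operators by a flat bundle of virtual rank zero and obtain a flat class in smooth $K$-theory. They regard these classes as higher $\rho$-invariants and propose to derive geometric consequences from them.

For a finite group the flat classes are torsion. The signature operator offers more. Its kernel has constant dimension, so that its $\eta$-forms yield \emph{real} characteristic classes of fibre bundles. Their usefulness depends on the following question. Which values do they take on bundles with a prescribed fibre $M$?

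\subsubsection{}
For a fibre homotopically trivial bundle over $S^k$ the period of such a class is the $\rho$-invariant of the total space. Wall's realization theorem provides many manifolds which are homotopy equivalent to $M\times S^k$ and have non-zero $\rho$-invariants. However, it only provides block bundles. They are known to fibre when $k$ is in the concordance stable range, which is linear in $\dim M$. Beyond this range the obstructions lie in largely unknown groups. We show that these obstructions always vanish rationally.

\subsubsection{}
Throughout the paper $M$ is a compact connected oriented smooth manifold of dimension $m$ with fundamental group $\pi$. There are maps of connected spaces
$$\bL(M)\stackrel{\omega}{\longrightarrow}\widetilde\cS(M)\longleftarrow\cS(M)\ .$$
The spaces $\cS(M)$ and $\widetilde\cS(M)$ classify smooth fibre bundles and block bundles with fibre $M$, together with a fibre homotopy trivialization. We have $\pi_k\bL(M)=L^s_{m+k+1}(\Z\pi)$ for $k\ge1$, and $\omega$ is Wall realization (see \ref{spaces}). An element of $S_k(M):=\pi_k\widetilde\cS(M)$ is called \emph{fibred} if it comes from $\pi_k\cS(M)$.

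\begin{theorem}\label{main}
There is an integer $m_0$ with the following property. If $m\ge m_0$, then for every finite connected CW-complex $B$ and every $\varphi\colon B\to\bL(M)$ there is an integer $a\ge1$ such that $\omega\circ(a\varphi)$ lifts to $\cS(M)$ up to homotopy.

In particular, for every $k\ge1$ and $x\in L^s_{m+k+1}(\Z\pi)$ some non-zero multiple of $\omega(x)$ is fibred.
\end{theorem}

The constant $m_0$ depends neither on $\pi$ nor on $B$. No assumption is made on assembly maps. In high degrees the theorem describes all fibred elements.

\begin{theorem}\label{fibering}
Let $M$ be closed, $m\ge m_0$ and $k>2m$. An element of $S_k(M)$ has a non-zero multiple which is fibred if and only if the associated homotopy equivalence to $M\times S^k$ preserves the rational Pontryagin classes.
\end{theorem}

\subsubsection{}
For finite $\pi$ we choose one representation from each pair $\{\alpha,\bar\alpha\}$ of non-trivial irreducible complex representations. For even $s$ we let $\cA_s$ be the set of these. For odd $s$ we let $\cA_s$ be the subset of those with $\alpha\not\cong\bar\alpha$.

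\begin{theorem}\label{groups}
Let $M$ be closed, $m\ge m_0$ and $k\ge2$. Let $r_k$ be the rank of the map
$$\pi_{k-1}\Diff(M)\otimes\Q\to\pi_{k-1}\Homeo(M)\otimes\Q\ .$$
\begin{enumerate}
\item If $\pi$ has torsion and $m+k\equiv3\pmod 4$, then $r_k\ge1$. In fact there are infinitely many fibre homotopically trivial smooth $M$-bundles over $S^k$ with pairwise non-homeomorphic total spaces.
\item If $\pi$ is finite and $m+k+1=2s$, then $r_k\ge|\cA_s|$.
\end{enumerate}
\end{theorem}

\subsubsection{}
If $M$ is closed and $m$ is odd, then the $\eta$-forms give a class $\rho_\alpha\in H^{ev}(B,\R)$ for every fibre homotopically trivialized $M$-bundle over $B$ and every unitary representation $\alpha$ of $\pi$ (see \ref{rhoforms}). We write $\rho_{\alpha,k}$ for its component of degree $k$.

\begin{theorem}\label{indep}
Let $M$ be closed of odd dimension $m\ge m_0$, and let $\pi$ be finite. Then no non-trivial polynomial relation between the classes
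$$\rho_{\alpha,k}\ ,\qquad k=2,4,6,\dots\ ,\quad\alpha\in\cA_{(m+k+1)/2}\ ,$$
holds for all such bundles. Each of these classes is non-zero on a bundle over $S^k$.
\end{theorem}

\subsubsection{}\label{depend}
One deep result enters the proof. It is the existence of topological $\R^d$-bundles over high-dimensional spheres with non-zero Pontryagin classes. Proposition \ref{core} states exactly which bundle is needed in which degree.

For bases of unbounded dimension we quote the preprint of Krannich and Kupers (Theorem \ref{kk}), which we do not reprove. If one only uses the published theorem of Kupers and Randal-Williams (Theorem \ref{krw}), then the same proof gives Theorems \ref{main}--\ref{indep} for $\dim B\le cm^2$ and $k\le cm^2$, with an absolute constant $c>0$.

\subsubsection{}
The construction goes as follows. We first realize a surgery obstruction by a smooth bundle $X\to S^d$, where $d$ is fixed and in the stable range. We then take a topological $S^d$-bundle $Y\to S^{4i}$ with a non-zero Pontryagin class and a fibre homotopy trivialization $t\colon Y\to S^d$.

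The pull-back $t^*X$ fibres over $S^{4i}$, and its fibre $X$ does not depend on $i$. Nevertheless its $\rho$-invariant is that of the product of $X$ with a $4i$-manifold of non-zero signature. The bundle $t^*X$ has exotic Pontryagin classes and is therefore not smooth. We insert it into $M$ along a copy of $X$ which bounds in $M$. The null-bordism removes the obstruction to smoothing and preserves the $\rho$-invariant.

\subsubsection{}
Subsection \ref{intro} collects the results which we quote, and Subsection \ref{related} compares with earlier work. In Section \ref{secrho} we set up a $\rho$-invariant with values in $L$-theory. The bundles are constructed in Section \ref{secconstr} and identified in Section \ref{secreal}. Section \ref{secappl} contains the applications.

\subsection{A short introduction to structure spaces and exotic Pontryagin classes}\label{intro}

\subsubsection{}\label{spaces}
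All automorphisms and bundles are taken relative to the boundary of the fibre. We let $\cS(M)$ be the base point component of $G(M)/\Diff(M)$, where $G(M)$ is the monoid of homotopy automorphisms. The space $\widetilde\cS(M)$ is its block analogue, and $\bL(M)$ is the base point component of Quinn's space of surgery problems \cite{Qu,BLR,WW}.

An element of $S_k(M)$ is represented by a simple homotopy equivalence $f\colon E\to M\times D^k$ of smooth manifolds which is a diffeomorphism on the boundary. It is fibred if $f$ can be chosen such that its second component is a smooth fibre bundle. For $k\ge2$ and $m\ge5$ the surgery sequence
\begin{equation}\label{ses}
\mathcal N_{k+1}(M)\to L^s_{m+k+1}(\Z\pi)\stackrel{\omega}{\to}S_k(M)\to\mathcal N_k(M)
\end{equation}
is an exact sequence of abelian groups. Here $\mathcal N_k(M):=[M\times D^k/\partial,G/O]$. The Hirzebruch class gives an isomorphism
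\begin{equation}\label{normal}
\mathcal N_k(M)\otimes\Q\cong\bigoplus_{l\ge1}H^{4l}(M\times D^k,\partial;\Q)\cong\bigoplus_{l\ge1}H_{m+k-4l}(M;\Q)\ .
\end{equation}
The fibred elements form a subgroup $F_k(M)\subseteq S_k(M)$. We have $F_1(M)=S_1(M)$, since every component of the block diffeomorphism group contains a diffeomorphism.

\subsubsection{}
The next statement combines the splitting theorem of Burghelea and Lashof with Igusa's estimate of the concordance stable range.

\begin{theorem}[\cite{BL82,Ig}]\label{bl}
If $N$ is a closed connected smooth manifold of dimension $n\ge3d+7$ and $d\ge2$, then $F_d(N)\otimes\Q=S_d(N)\otimes\Q$.
\end{theorem}

We also need smoothing theory for bundles. We write $T(E/B)$ for the vertical tangent microbundle of a bundle of manifolds $E\to B$.

\begin{theorem}[{\cite[Essay V]{KS}, \cite{BL74}}]\label{smoothing}
Let $m\ge5$. Let $E\to D^k$ be a topological $M$-bundle which is identified with the product bundle near the boundary of $E$. If the resulting vector bundle structure on $T(E/D^k)$ near the boundary extends over $E$, then $E$ is isomorphic to a smooth bundle relative to the boundary.
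\end{theorem}

\subsubsection{}
The class $p_i$ of a vector bundle of rank $d$ vanishes rationally for $2i>d$. Weiss \cite{We} discovered that this fails for topological $\R^d$-bundles.

\begin{ddd}
We say that $W(d,i)$ holds if there is a topological $\R^d$-bundle $\xi$ over $S^{4i}$ whose rational Pontryagin class $p_i(\xi)$ is non-zero.
\end{ddd}

Over a sphere it is equivalent to require that the Hirzebruch class $L_i(\xi)$ is non-zero. Clearly $W(d,i)$ implies $W(d+1,i)$. We state the following two results in the weak forms which suffice here.

\begin{theorem}[Kupers and Randal-Williams \cite{KRW}]\label{krw}
There is a constant $C$ such that $W(2n,i)$ holds whenever $n\ge3$ and $4i$ lies in none of the intervals $[2r(n-2)-C,\,2rn+C]$, $r\ge1$.
\end{theorem}

\begin{theorem}[Krannich and Kupers \cite{KK}]\label{kk}
There is an integer $d_0$ such that $W(d_0,i)$ holds for all $i\ge1$.
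\end{theorem}

We may assume $d_0\ge4$. Our proof then gives $m_0=8d_0+23$. The quadratic range in \ref{depend} comes from the next lemma.

\begin{lem}\label{quadratic}
Theorem \ref{krw} implies $W(d,i)$ for all sufficiently large $d$ and all $1\le i\le d^2/300$.
\end{lem}
\begin{proof}
For $i<d/4$ one can take a vector bundle. Otherwise put
$$r:=\lceil 8i/d\rceil\ ,\qquad n:=\lfloor(4i+C)/2r\rfloor+3\ .$$
Then $2\le r\le12i/d$ and $4i<2r(n-2)-C$. For large $d$ we have $2n\le d$. Moreover $4i/r\ge d/3$ and $6r\le 6d/25$. Hence, again for large $d$,
$$2(r-1)n+C\le4i-4i/r+6r+2C<4i\ .$$
So $4i$ lies between two consecutive intervals, and $W(2n,i)$ holds.
\end{proof}

\subsection{Related results}\label{related}

\subsubsection{}
The problem of fibring a manifold over a sphere goes back to Casson \cite{Ca}. Its treatment by surgery and concordance theory is developed in \cite{BLR,BL82,WW}. In the stable range Theorem \ref{main} is known by these works, and Hsiang and Jahren \cite{HJ} studied the diffeomorphism groups of spherical space forms in this way. The same method gives the bundles with non-zero index in \cite{HSS}.

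Outside the stable range a block bundle need not be a fibre bundle. The tangential obstruction which appears in Theorem \ref{fibering} was used by Ebert and Randal-Williams \cite{ERW}. The new part of that theorem is the sufficiency.

\subsubsection{}
Rational homotopy classes of diffeomorphisms in arbitrarily high degrees are known for discs, see e.g.\ \cite{Wat}. By the Alexander trick the bundles obtained by inserting such classes into $M$ are topologically trivial. Ours are detected by the homeomorphism type of the total space.

Chang and Weinberger \cite{CW} showed that torsion in the fundamental group leads to infinitely many manifolds in a homotopy type of dimension $4l+3\ge7$. Theorem \ref{groups} says that infinitely many of their examples in the homotopy type of $M\times S^k$ fibre over $S^k$.

\subsubsection{}
The invariant of Section \ref{secrho} is a variant of Weinberger's higher $\rho$-invariant \cite{Wb}, and we claim no originality for it. Geometric forms of periodicity for block structures are given in \cite{CaW,CM}. The transfer of coordinates from the base to the fibre in \ref{insert} is the Gromoll map.

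Galatius and Randal-Williams \cite{GRW} use $\rho$-invariants of fake lens spaces to prove that the topological Pontryagin classes are algebraically independent. Our argument runs in the opposite direction, from Pontryagin classes to $\rho$-invariants. Its new points are the pull-back along an exotic sphere bundle and the smoothing of the result.

\section{Definition of the $\rho$-invariant via cycles and bordisms}\label{secrho}

\subsection{Symmetric signatures}

\subsubsection{}\label{sym}
We set $\Lambda_p:=L^s_p(\Z\pi)\otimes\Q$. Rationally there is no difference between the decorations, or between quadratic and symmetric $L$-groups. A finite oriented Poincar\'e complex $P$ of dimension $p$ with a map to $M$ therefore has a symmetric signature $\sigma(P)\in\Lambda_p$. We use the following properties, see \cite{Ra} and \cite[Chapter 13B]{Wa}.
\begin{enumerate}
\item[(S1)] $\sigma$ is additive and invariant under Poincar\'e bordism over $M$.
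\item[(S2)] If $K$ is a closed oriented topological $4i$-manifold and $K\times P$ maps to $M$ through $P$, then $\sigma(K\times P)=\sign(K)\,\sigma(P)$ under the periodicity isomorphism $\Lambda_{p+4i}\cong\Lambda_p$.
\item[(S3)] If a degree one normal map $V\to V'$ is a simple homotopy equivalence on the boundary, then its surgery obstruction is rationally equal to $\sigma(V\cup_\partial-V')$.
\item[(S4)] There is a linear map $\mu\colon\bigoplus_{l\ge0}H_{p-4l}(M;\Q)\to\Lambda_p$ such that $\sigma(P)=\mu(u_*(L(P)\cap[P]))$ for every closed manifold $u\colon P\to M$. Under (\ref{normal}) the first map in (\ref{ses}) is given by $\mu$.
\end{enumerate}

\subsubsection{}
Let $A_p\subseteq\Lambda_p$ be spanned by the symmetric signatures of closed oriented topological $p$-manifolds over $M$. Smooth manifolds span the same subspace, since the two bordism theories agree rationally.

\begin{lem}\label{kill}
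For $k\ge2$ the map $\omega\colon\Lambda_{m+k+1}\to S_k(M)\otimes\Q$ vanishes on $A_{m+k+1}$.
\end{lem}
\begin{proof}
We have $H_{m+k+1}(M;\Q)=0$. By (\ref{normal}) and (S4) the image of $\mathcal N_{k+1}(M)\otimes\Q$ is therefore the whole image of $\mu$, which contains $A_{m+k+1}$. Now use (\ref{ses}).
\end{proof}

\subsubsection{}\label{three}
Let $C_1,C_2,C_3$ be oriented Poincar\'e pairs over $M$ with a common boundary. We glue $(C_1\cup-C_2)\times I$ to $(C_2\cup-C_3)\times I$ along $C_2\times\{1\}$, where $I=[0,1]$. The result is a bordism from
$$(C_1\cup-C_2)\sqcup(C_2\cup-C_3)\quad\text{to}\quad C_1\cup-C_3\ .$$
It is a manifold if the $C_l$ are manifolds. It is natural for homotopy equivalences relative to the common boundary.

\subsection{The invariant}

\subsubsection{}
In this subsection manifolds are topological and oriented.

\begin{ddd}
A \emph{cycle} is an orientation preserving homotopy equivalence $f\colon P'\to P$ of closed $p$-manifolds together with a map $u\colon P\to M$. It is \emph{admissible} if $(P',uf)$ and $(P,u)$ are bordant over $M$. A \emph{bordism of cycles} is a homotopy equivalence of bordisms over $M$ which restricts to the given cycles at the ends.
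\end{ddd}

For an admissible cycle we choose a manifold $V$ over $M$ with $\partial V=P'\sqcup-P$. Attaching the mapping cylinder of $f$ to $\partial V$ gives a Poincar\'e complex $V_f$ over $M$.

\begin{ddd}
We set $\rho(f):=[\sigma(V_f)]\in\Lambda_{p+1}/A_{p+1}$.
\end{ddd}

\begin{lem}\label{props}
The class $\rho(f)$ is well-defined and additive under disjoint unions. It has the following properties.
\begin{enumerate}
\item Identity maps and null-bordant cycles are admissible and have $\rho=0$.
\item A cycle which is bordant to an admissible one is admissible, and the two have the same $\rho$-invariant.
\item Let $f\colon P'\to P$ and $g\colon P''\to P'$, where $P'$ maps to $M$ by $uf$. If two of the cycles $f,g,fg$ are admissible, then so is the third, and $\rho(fg)=\rho(f)+\rho(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V'$ be a second choice. We apply \ref{three} to $V$, the mapping cylinder and $V'$, and get $\sigma(V_f)-\sigma(V'_f)=\sigma(V\cup-V')\in A_{p+1}$. Additivity is clear, and reversing the orientation changes the sign of $\rho$.

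For an identity map we can take $V_f=P\times S^1$. If $f$ bounds a homotopy equivalence $C'\to C$, then we take $V=C'\sqcup-C$. In this case $V_f$ is homotopy equivalent to the double of $C$, which bounds. This proves (1).

Assume that $f_0$ is bordant to the admissible cycle $f_1$. The sources are bordant over $M$, and so are the targets. Hence $f_0$ is admissible, and (2) follows by applying (1) to $f_0\sqcup-f_1$.

In (3) the assertion about admissibility is clear. Let $V$ and $W$ be bordisms for $f$ and $g$. We cut both $V_f$ and $W_g$ along $P'$ and reglue crosswise. By \ref{three} with $C_2=P'\times I$ this does not change the bordism class. The result is $V\cup_{P'}W$, closed up by the concatenation of the two mapping cylinders. It is homotopy equivalent to $(V\cup_{P'}W)_{fg}$ over $M$.
\end{proof}

\subsubsection{}\label{excision}
Let $f\colon R'\to R$ be a homotopy equivalence of compact manifolds over $M$ which is a homeomorphism on the boundary. If $C$ is a manifold over $M$ with $\partial C=-\partial R$, then $f\cup\id_C$ is a cycle. By \ref{three} the cycles for two choices $C,C'$ differ, up to bordism, by the identity of $C\cup-C'$. Hence admissibility and the class
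$$\rho(f):=\rho(f\cup\id_C)$$
do not depend on $C$. For the same reason they do not change if we enlarge $R$ and extend $f$ by the identity.

\subsubsection{}
This applies to the elements of $S_k(M)$. A sum of two elements is the extension by the identity of their disjoint union. So $\rho$ is additive on admissible elements.

The element $\omega(x)$ is one end of a normal bordism with surgery obstruction $x$ whose other end is the identity. It is therefore admissible. By (S3) we have
\begin{equation}\label{rhowall}
\rho(\omega(x))=\pm[x]\ ,
\end{equation}
where the sign only depends on conventions.

\section{Construction of the bundles}\label{secconstr}

\subsection{Two auxiliary bundles}

\subsubsection{}\label{numbers}
In this section we fix integers $d\ge4$ and $k\ge2$, and we assume $m\ge8d+23$. We define $n,j,i$ by
$$3d+7\le n\le3d+10\ ,\qquad j:=m-n-d\ ,\qquad 4i=j+k\ .$$
Exactly one of the four values of $n$ makes $i$ an integer. Note that
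\begin{equation}\label{ineq}
j-1>n+d+1\ ,\qquad 4i>2d\ ,\qquad m+k=n+d+4i\ .
\end{equation}
We assume that $W(d,i)$ holds.

\subsubsection{}
We choose a closed connected oriented smooth $n$-manifold $N$ with a map $u\colon N\to M$ which is an isomorphism on fundamental groups, and with a stable isomorphism $TN\cong u^*TM$. These are obtained from the constant map on the stably framed sphere $S^n$ by surgeries on spheres of dimension $0$ and $1$, see \cite[Chapter 1]{Wa}. Spaces over $N$ will be regarded as spaces over $M$ by means of $u$.

\subsubsection{}\label{defX}
Let $x_0\in L^s_{n+d+1}(\Z\pi)$ be such that $\omega(x_0)\in S_d(N)$ is fibred. By Theorem \ref{bl} every element has a non-zero multiple with this property. We get a smooth $N$-bundle $q\colon X\to S^d$ with a fibre homotopy equivalence
$$h=(g,q)\colon X\to N\times S^d\ .$$
By (\ref{rhowall}) the cycle $h$ is admissible over $M$. More precisely, the normal bordism $V$ from $N\times S^d$ to $X$ satisfies
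\begin{equation}\label{sigmah}
\sigma(V_h)=\pm x_0\in\Lambda_{n+d+1}\ .
\end{equation}

\subsubsection{}\label{defU}
The manifold $Z:=V\cup(N\times D^{d+1})$ has boundary $X$. It has a map $z\colon Z\to N$ which extends $g$. The normal data give a stable isomorphism
$$TZ\cong z^*TN\cong(uz)^*TM\ .$$
By (\ref{ineq}) the codimension $m-\dim Z=j-1$ exceeds $\dim Z$. Hence $uz$ is homotopic to an embedding into the interior of $M$. Its normal bundle is stably trivial, and thus trivial.

After adding a collar we obtain an orientation preserving embedding of codimension zero
$$U:=\big(Z\cup_X(X\times[0,2])\big)\times[-1,2]^{j-1}\subset M\ .$$
The interior of $U$ contains $X\times I^j=X\times[0,1]\times[0,1]^{j-1}$. The inclusion of $X\times I^j$ into $M$ is homotopic to $ug\circ\pr_X$.

\subsubsection{}\label{frame}
The standard trivialization of $TS^d\oplus\R$ gives a splitting
$$TM|_{X\times I^j}\cong\big(T(X/S^d)\oplus\R^{j-1}\big)\oplus\R^{d+1}\ .$$
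Here and below we omit obvious pull-backs. The Stiefel manifold of $(d+1)$-frames in $\R^m$ is $(m-d-2)$-connected, and $m-d-2\ge\dim Z$. The pair $(U,X\times I^j)$ is homotopy equivalent to $(Z,X)$. So the last summand extends over $U$, and we get
$$TM|_U\cong\tau\oplus\R^{d+1}\ ,\qquad\tau|_{X\times I^j}=T(X/S^d)\oplus\R^{j-1}\ .$$

\subsubsection{}\label{defY}
Let $\xi$ be as in $W(d,i)$. We let $p\colon Y\to S^{4i}$ be its fibrewise one-point compactification. The rational homotopy of the classifying space of oriented $S^d$-fibrations is concentrated in degree $d+1$ or $2d$, and $4i>2d$. After replacing $\xi$ by a multiple we thus have a fibre homotopy equivalence
$$(t,p)\colon Y\to S^d\times S^{4i}\ .$$
We fix a cube $I^{4i}\subset S^{4i}$. We can arrange that $Y$ is the product bundle, and that $t$ is the projection, over a neighbourhood $O$ of the complement of the open cube.

\subsubsection{}
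Let $\zeta$ be the fibrewise open cone on $Y$. It is an $\R^{d+1}$-bundle over $S^{4i}$ which is trivialized over $O$. The complement of its zero section is $Y\times\R$. By radial contraction its vertical tangent microbundle is pulled back from the zero section. Therefore
\begin{equation}\label{tanY}
T(Y/S^{4i})\oplus\R\cong p^*\zeta\ .
\end{equation}
After shrinking $O$ we can assume that this is the standard trivialization of $TS^d\oplus\R$ over $O$. Restriction to the zero section of $\xi$ shows that $L_i(\zeta)=L_i(\xi)$.

\begin{lem}\label{lemK}
There is a closed oriented topological $4i$-manifold $K$ with $\sign(K)\ne0$ such that $(Y,t)$ is bordant over $S^d$ to $(K\times S^d,\pr_{S^d})$.
\end{lem}
\begin{proof}
By topological transversality \cite[Essay III]{KS} a bordism class over $S^d$ is determined by the bordism classes of the underlying manifold and of a transverse preimage of a point. Let $K\subset Y$ be such a preimage. The manifold $Y$ bounds the fibrewise closed cone, and $K\times S^d$ bounds, too. This gives the required bordism.

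The normal bundle of $K$ is trivial, and $L(Y)=p^*L(\zeta)$ by (\ref{tanY}). Since $(t,p)$ is a homotopy equivalence, the map $p|_K$ has degree $\pm1$. The signature theorem now gives
$$\sign(K)=\langle p^*L_i(\zeta),[K]\rangle=\pm\langle L_i(\xi),[S^{4i}]\rangle\ne0\ .\qedhere$$
\end{proof}

\subsection{A topological bundle with fibre $M$}

\subsubsection{}
We form the pull-back
$$X_Y:=\{(x,y)\in X\times Y\mid q(x)=t(y)\}\ .$$
It is an $N$-bundle over $Y$. Over a small disc in $S^{4i}$ the bundle $Y$ is trivial, and $t$ is homotopic to the projection to $S^d$. Therefore $X_Y\to S^{4i}$ is a topological fibre bundle with fibre $X$. The map
$$f_0\colon X_Y\to X\times S^{4i}\ ,\qquad f_0(x,y):=(x,p(y))$$
is a fibre homotopy equivalence, and it is the identity over $O$.

\subsubsection{}\label{insert}
Let $E_0$ be the part of $X_Y$ over $I^{4i}=I^j\times I^k$. From now on we regard the first $j$ coordinates as fibre coordinates. We set
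$$R:=X\times I^j\times I^k\subset M\times I^k\ ,\qquad E:=\overline{(M\times I^k)\setminus R}\ \cup\ E_0\ .$$
The two pieces are glued along $X\times\partial I^j\times I^k$. We extend $f_0$ by the identity and obtain a map over $I^k$
$$f\colon E\to M\times I^k\ .$$

We check that $E\to I^k$ is a topological $M$-bundle. Fix $b\in\partial I^k$. The subcomplex
$$J:=(\partial I^j\times I^k)\cup(I^j\times\{b\})\subset\partial I^{4i}$$
is a deformation retract of the cube. So the given trivialization of $E_0$ over $J$ extends over the cube. This yields a homeomorphism $E\cong M\times I^k$ over $I^k$, which need not agree with $f$ over $\partial I^k$.

The map $f$ is a fibre homotopy equivalence and is the identity near the boundary of $E$. We always use $f$ to identify $E$ with the product bundle there. It is a simple equivalence, since it is the identity on one fibre.

\subsection{Smoothing}

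\subsubsection{}
The goal of this subsection is the following result.

\begin{prop}\label{smooth}
There is an isomorphism of $m$-dimensional microbundles
$$T(E/I^k)\cong f^*\pr_M^*TM$$
which is the standard one near the boundary of $E$. Consequently $E$ can be made a smooth $M$-bundle relative to the boundary.
\end{prop}

The second assertion follows from the first by Theorem \ref{smoothing}. We prove the first in the next three paragraphs. No stabilization of $T(E/I^k)$ will be used.

\subsubsection{}
If $P\to Q\to B$ are bundles of topological manifolds, then
\begin{equation}\label{split}
T(P/B)\cong T(P/Q)\oplus T(Q/B)\ .
\end{equation}
To obtain such an isomorphism one chooses homeomorphisms $P_{y'}\to P_y$, depending continuously on $(y,y')$ near the diagonal of $Q\times_BQ$ and equal to the identity on the diagonal. They exist since the diagonal is a neighbourhood deformation retract. By the homotopy extension property they can be prescribed near a part on which the bundles are smooth. There we take the parallel transport of a connection, so that (\ref{split}) becomes the usual linear splitting.

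\subsubsection{}
We apply (\ref{split}) to the tower $E_0\to Y|_{I^{4i}}\to I^{4i}\to I^k$. Using (\ref{tanY}) we get
\begin{align}
T(E/I^k)|_{E_0}&\cong T(X/S^d)\oplus T(Y/S^{4i})\oplus\R^j\nonumber\\
&\cong f_0^*\big(T(X/S^d)\oplus\R^{j-1}\oplus\zeta\big)=f_0^*(\tau\oplus\zeta)\ .\label{tanE}
\end{align}
Near $\partial E_0$ this is the splitting of \ref{frame}.

The trivialization over $O$ allows us to regard $\zeta$ as a bundle on $I^{4i}/\partial I^{4i}$. Let
$$c\colon U\times I^k\to I^{4i}/\partial I^{4i}$$
be the projection on $R$ and the constant map to the base point outside $R$. Let $\theta$ be the microbundle on $M\times I^k$ which is $\tau\oplus c^*\zeta$ on $U\times I^k$ and $TM$ elsewhere. The splitting \ref{frame} identifies $\theta$ with $TM$ on the whole complement of $R$. Hence (\ref{tanE}) extends by the identity to an isomorphism
$$T(E/I^k)\cong f^*\theta\ .$$

\subsubsection{}
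At this point we use that $X$ bounds in $M$. Let $s\colon U\to[0,2]$ be the collar coordinate, extended by zero over $Z$. Let $v\colon U\to[-1,2]^{j-1}$ be the normal coordinate. We identify $I^{4i}/\partial I^{4i}$ with the quotient of $\R^{4i}$ by the complement of the open cube. Then
$$c_\lambda(w,b):=(s(w)+\lambda,\,v(w),\,b)\ ,\qquad\lambda\in[0,1]\ ,$$
is a homotopy from $c$ to the constant map. It keeps $\partial(U\times I^k)$ at the base point.

It follows that $c^*\zeta$ is trivial relative to $\partial(U\times I^k)$. Thus $\theta\cong\pr_M^*TM$ relative to the boundary of $M\times I^k$. This finishes the proof of Proposition \ref{smooth}.\qed

\section{The realization theorem}\label{secreal}

\subsection{Calculation of the $\rho$-invariant}

\subsubsection{}
We keep the notation of Section \ref{secconstr}. After a choice of smoothing the map $f$ defines an element $e\in F_k(M)$.

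\begin{prop}\label{calc}
The element $e$ is admissible. Under the periodicity isomorphism $\Lambda_{n+d+1}\cong\Lambda_{m+k+1}$ we have
$$\rho(e)=\pm\sign(K)\,[x_0]\ .$$
\end{prop}
\begin{proof}
We map $X\times S^{4i}$ to $M$ by $ug\circ\pr_X$. On $R$ this map is homotopic to the given one by \ref{defU}. Both $f$ and $f_0$ are extensions by the identity of the map $E_0\to R$. By \ref{excision} it is therefore enough to consider the cycle $f_0$.

We define $h_Y\colon X_Y\to N\times Y$ by $h_Y(x,y):=(g(x),y)$. This is the pull-back of $h$ along $t$. We have the equality
\begin{equation}\label{square}
(h\times\id_{S^{4i}})\circ f_0=(\id_N\times(t,p))\circ h_Y
\end{equation}
of maps to $N\times S^d\times S^{4i}$, since both sides send $(x,y)$ to $(g(x),q(x),p(y))$. We consider the three cycles other than $f_0$.

The cycle $h\times\id_{S^{4i}}$ bounds $h\times\id_{D^{4i+1}}$.

The cycle $\id_N\times(t,p)$ bounds as well. Indeed, $(t,p)$ extends to a homotopy equivalence from the fibrewise closed cone on $Y$ to $D^{d+1}\times S^{4i}$.

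Finally, let $C\to S^d$ be the bordism of Lemma \ref{lemK}. The pull-back of $h$ to $C$ is a fibre homotopy equivalence $X_C\to N\times C$. It is a bordism of cycles from $h_Y$ to $\id_K\times h$. The latter cycle is admissible by means of $K\times V$. By (S2) and (\ref{sigmah}) its $\rho$-invariant is represented by
$$\sigma(K\times V_h)=\pm\sign(K)\,x_0\ .$$

All these bordisms lie over $N$, and hence over $M$. Applying Lemma \ref{props} to (\ref{square}) we see that $f_0$ is admissible, and that $\rho(f_0)=\rho(h_Y)=\pm\sign(K)[x_0]$.
\end{proof}

\subsection{Bundles over spheres}

\subsubsection{}

\begin{prop}\label{core}
Let $d\ge4$, $m\ge8d+23$ and $k\ge2$. Assume that $W(d,i)$ holds for the integer $i\le(m+k)/4$ defined in \ref{numbers}. Then
$$\omega(\Lambda_{m+k+1})\subseteq F_k(M)\otimes\Q\ .$$
\end{prop}
\begin{proof}
The elements $x_0$ allowed in \ref{defX} span $\Lambda_{n+d+1}\cong\Lambda_{m+k+1}$. We fix one of them and construct $e$ as above.

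By Proposition \ref{smooth} the map $f$ preserves the tangent microbundle relative to the boundary. By the topological invariance of the Hirzebruch class and (\ref{normal}), the normal invariant of $e$ has finite order. The exactness of (\ref{ses}) gives an integer $a\ge1$ and $y\in L^s_{m+k+1}(\Z\pi)$ with $ae=\omega(y)$.

We apply $\rho$ to this equation. Proposition \ref{calc} and (\ref{rhowall}) give
$$y\equiv\pm a\,\sign(K)\,x_0\pmod{A_{m+k+1}}\ .$$
Lemma \ref{kill} now implies
$$e=\pm\sign(K)\,\omega(x_0)\quad\text{in }S_k(M)\otimes\Q\ .$$
The assertion follows since $\sign(K)\ne0$.
\end{proof}

\subsubsection{}\label{choice}
Let $m\ge m_0:=8d_0+23$. By Theorem \ref{kk} the proposition applies to all $k\ge2$. Together with $F_1(M)=S_1(M)$ this proves the second assertion of Theorem \ref{main}.

In order to avoid Theorem \ref{kk} one takes $d:=\lfloor(m-23)/8\rfloor$ for large $m$. By Lemma \ref{quadratic} the proposition then applies whenever $m+k\le d^2/75$. This is the range announced in \ref{depend}.

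\subsubsection{}
\begin{proof}[Proof of Theorem \ref{fibering}]
Gluing in $M\times D^k$ turns an element of $S_k(M)$ into a homotopy equivalence $\bar f\colon\bar E\to M\times S^k$. The group $H^*(M\times D^k,\partial)$ injects into $H^*(M\times S^k)$. If $\bar f$ preserves the rational Pontryagin classes, then the normal invariant has finite order by (\ref{normal}). A multiple of the element thus lies in the image of $\omega$, and a further multiple is fibred.

Conversely, let $\bar E\to S^k$ be a smooth bundle. Its stable tangent bundle is represented by the vertical tangent bundle, which has rank $m$. Hence $p_l(\bar E)=0=\bar f^*p_l(M\times S^k)$ rationally for $4l>2m$. For $4l\le2m<k$ the two classes agree because restriction to a fibre is injective in this degree. So fibred elements have normal invariants of finite order. The same is then true for every element with a non-zero fibred multiple.
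\end{proof}

\subsection{General base spaces}

\subsubsection{}\label{hspace}
We embed $N$ into $M$ with trivial normal bundle as in \ref{defU}. A tubular neighbourhood has the form $M'=N\times I^{m-n}$, and its inclusion into $M$ is an isomorphism on fundamental groups. Extension by the identity gives an equivalence $\bL(M')\simeq\bL(M)$ and compatible maps of structure spaces.

Stacking in the cube direction turns $\bL(M')$, $\widetilde\cS(M')$ and $\cS(M')$ into homotopy associative and homotopy commutative $H$-spaces. The maps between them are $H$-maps.

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{main}]
For a connected $H$-space $T$ of this kind the set $[B,T]$ is an abelian group. There is an isomorphism
$$[B,T]\otimes\Q\cong\bigoplus_{k\ge1}\mathrm{Hom}\big(H_k(B;\Q),\pi_k(T)\otimes\Q\big)$$
which is natural for $H$-maps. It is given by projecting the induced map on homology to the indecomposables of $H_*(T;\Q)$, which are $\pi_*(T)\otimes\Q$ by the Milnor--Moore theorem. Bijectivity follows by induction over the cells of $B$.

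We apply \ref{choice} to $M'$. It shows that the image of $\pi_k\bL(M')\otimes\Q$ in $S_k(M')\otimes\Q$ is contained in the image of $\pi_k\cS(M')\otimes\Q$ for all $k\le\dim B$. Hence the image of $\varphi$ in $[B,\widetilde\cS(M')]\otimes\Q$ comes from $[B,\cS(M')]\otimes\Q$. So a positive multiple of $\omega\circ\varphi$ lifts to $\cS(M')$, and we compose with $\cS(M')\to\cS(M)$.
\end{proof}

\section{Higher $\rho$-invariants and automorphism groups}\label{secappl}

In this section $M$ is closed and $k\ge2$. For $e\in S_k(M)$ we let $\bar E(e)$ denote the associated closed manifold. Its fundamental group is $\pi$.

\subsection{Homotopy groups}

\subsubsection{}
Let $m+k+1=2s$, and let $\alpha$ be a finite-dimensional unitary representation of $\pi$. We write $\rho_\alpha(P)$ for the Atiyah--Patodi--Singer invariant of a closed manifold $P$. It vanishes for $M\times S^k$ because of the reflection of $S^k$. The signature theorem \cite{APS}, applied to Wall's normal bordism, therefore gives
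\begin{equation}\label{aps}
\rho_\alpha\big(\bar E(\omega(x))\big)=\pm\big(\sign_\alpha(x)-\dim(\alpha)\,\sign(x)\big)\ .
\end{equation}
For even $s$ the Cheeger--Gromov invariant satisfies the analogous formula
\begin{equation}\label{cg}
\rho^{(2)}\big(\bar E(\omega(x))\big)=\pm\big(\sign^{(2)}(x)-\sign(x)\big)\ ,
\end{equation}
see \cite{CW}. The number $\rho^{(2)}$ is invariant under orientation preserving homeomorphisms \cite{CW}. For finite $\pi$ the same holds for $\rho_\alpha$, see \cite[Chapter 14B]{Wa}.

\subsubsection{}\label{multi}
Let $\pi$ be finite. By \cite[Chapter 13A]{Wa} the multisignature $x\mapsto(\sign_\alpha(x))_\alpha$ identifies $\Lambda_{2s}$ with the space of rational vectors $(n_\alpha)$, indexed by the irreducible representations, such that $n_{\bar\alpha}=(-1)^sn_\alpha$.

Let $\beta\in\cA_s$. We apply Theorem \ref{main} to a non-zero vector supported on $\{\beta,\bar\beta\}$. By (\ref{aps}) we get a fibred element $e_\beta$ in the image of $\omega$ such that, for $\alpha\in\cA_s$,
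\begin{equation}\label{dual}
\rho_\alpha(\bar E(e_\beta))\ne0\quad\Longleftrightarrow\quad\alpha=\beta\ .
\end{equation}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{groups}]
We start with (2). We lift the $e_\beta$ to $\pi_k\cS(M)$ and map them to $\pi_kB\Diff(M)=\pi_{k-1}\Diff(M)$. Assume that an integral linear combination of these classes vanishes in $\pi_kB\Homeo(M)$. Then its total space is homeomorphic to $M\times S^k$, so all its invariants $\rho_\alpha$ vanish. By (\ref{aps}) and (\ref{dual}) all coefficients are zero.

For (1) let $\Gamma\subseteq\pi$ be a non-trivial finite cyclic subgroup. We choose a class in $L^s_{2s}(\Z\Gamma)$ whose multisignature is $b\ne0$ times the trivial representation. Its signature is $b$, and its $L^2$-signature is $b/|\Gamma|$. Both numbers are preserved by induction to $\pi$.

By Theorem \ref{main} the induced class has a non-zero multiple $x$ such that $\omega(x)$ is fibred. By (\ref{cg}) the total spaces of the bundles for $x,2x,3x,\dots$ have distinct non-zero values of $|\rho^{(2)}|$. They are therefore not homeomorphic to each other or to $M\times S^k$. In particular the bundle for $x$ has infinite order in $\pi_kB\Homeo(M)$.
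\end{proof}

\subsection{$\eta$-forms}

\subsubsection{}\label{rhoforms}
Let $m$ be odd, and let $E\to B$ be a smooth $M$-bundle over a compact manifold with a fibre homotopy trivialization. A unitary representation $\alpha$ of $\pi$ determines a flat bundle on $E$. We choose a vertical metric and a horizontal distribution.

By Hodge theory the kernels of the twisted odd signature operators have constant dimension. Hence the Bismut--Cheeger form $\eta_\alpha\in\Omega^{ev}(B)$ is defined \cite{BC,Da}. With the appropriate normalization it satisfies
$$d\eta_\alpha=\dim(\alpha)\int_{E/B}L(\nabla^{T(E/B)})\ .$$

\begin{ddd}
The \emph{higher $\rho$-invariant} is the class
$$\rho_\alpha:=[\eta_\alpha-\dim(\alpha)\,\eta_1]\in H^{ev}(B,\R)\ .$$
\end{ddd}

This class is natural under pull-back. Applying this to $I\times B$ we see that it does not depend on the geometric choices.

\subsubsection{}
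Let $B=S^k$ with $k$ even. We use the adiabatic limit formula for the signature operator \cite{Da}; for twisted coefficients see also \cite[Section 5]{BM}. It expresses the limit of the $\eta$-invariant of $E$ as the sum of two terms.

The first term is the integral of $L(\nabla^{TB})\wedge\eta_\alpha$, and $L(\nabla^{TB})=1$ for the round metric. The second is determined by the differentials $d_r$, $r\ge2$, of the Leray spectral sequence. It vanishes since the bundle is fibre homotopically trivial. There is no $\eta$-invariant of the base because $k$ is even. The Atiyah--Patodi--Singer invariant does not depend on the metric, so we obtain
\begin{equation}\label{period}
\langle\rho_{\alpha,k},[S^k]\rangle=c_{m,k}\,\rho_\alpha(E)\ .
\end{equation}
The constant $c_{m,k}\ne0$ only reflects normalizations.

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{indep}]
We write $v=(\alpha,k)$ for the indices in the theorem and set $|v|:=k$. By (\ref{dual}) and (\ref{period}) there is for each $v$ a bundle over $S^{|v|}$ on which $\rho_v$ is non-zero and all other $\rho_{v'}$ vanish. By the proof of Theorem \ref{main} it can be chosen to come from a map $\psi_v\colon S^{|v|}\to\cS(M')$, with $M'$ as in \ref{hspace}.

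Let $P\ne0$ be a polynomial in the classes $\rho_v$. We choose a monomial $\rho_{v_1}\cdots\rho_{v_r}$ of minimal length which occurs in $P$. If $r=0$, then $P$ is non-zero on the bundle over a point. Otherwise the $H$-space product of the maps $\psi_{v_l}$ gives a bundle over
$$B:=S^{|v_1|}\times\dots\times S^{|v_r|}\ .$$
Let $u_l$ be the generator of the cohomology of the $l$th factor. Restriction to the factors shows that
$$\rho_v=b_v\sum_{l\colon v_l=v}u_l+(\text{terms of length at least two in the }u_l)\ ,\qquad b_v\ne0\ .$$

We consider the coefficient of $u_1\cdots u_r$ in the class defined by $P$. Monomials of length greater than $r$ do not contribute to it. Among those of length $r$ only the chosen one contributes. Its contribution is non-zero because all $u_l$ have even degree.
\end{proof}

\section{Conclusion}

Rationally, and for manifolds of large dimension, Wall realization can be carried out by smooth fibre bundles over any finite complex. As a consequence the real higher $\rho$-invariants of the signature operator are non-trivial for a fixed fibre in arbitrarily high degrees, and they detect homotopy groups of diffeomorphism and homeomorphism groups.

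Several questions remain. We have not tried to optimize $m_0$. Some lower bound is necessary, since the diffeomorphism groups of three-dimensional lens spaces have the homotopy type of compact Lie groups. We have no control over the multiple in Theorem \ref{main}. Finally, for $k$ between the stable range and $2m$ we have not determined which normal invariants of infinite order are realized by smooth bundles.

\begin{thebibliography}{KRW}

\bibitem[APS]{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975).

\bibitem[BC]{BC} J.-M. Bismut and J.~Cheeger, \emph{$\eta$-invariants and their adiabatic limits}, J. Amer. Math. Soc. 2 (1989).

\bibitem[BL1]{BL74} D.~Burghelea and R.~Lashof, \emph{The homotopy type of the space of diffeomorphisms I}, Trans. Amer. Math. Soc. 196 (1974).

\bibitem[BL2]{BL82} D.~Burghelea and R.~Lashof, \emph{Geometric transfer and the homotopy type of the automorphism groups of a manifold}, Trans. Amer. Math. Soc. 269 (1982).

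\bibitem[BLR]{BLR} D.~Burghelea, R.~Lashof and M.~Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math. 473, Springer, 1975.

\bibitem[BM]{BM} U.~Bunke and X.~Ma, \emph{Index and secondary index theory for flat bundles with duality}, in: Aspects of boundary problems in analysis and geometry, Birkh\"auser, 2004.

\bibitem[BS]{BS} U.~Bunke and T.~Schick, \emph{Smooth $K$-theory}, Ast\'erisque 328 (2009).

\bibitem[Ca]{Ca} A.~Casson, \emph{Fibrations over spheres}, Topology 6 (1967).

\bibitem[CaW]{CaW} S.~Cappell and S.~Weinberger, \emph{A geometric interpretation of Siebenmann's periodicity phenomenon}, in: Geometry and topology (Athens, 1985), Dekker, 1987.

\bibitem[CM]{CM} D.~Crowley and T.~Macko, \emph{The additivity of the $\rho$-invariant and periodicity in topological surgery}, Algebr. Geom. Topol. 11 (2011).

\bibitem[CW]{CW} S.~Chang and S.~Weinberger, \emph{On invariants of Hirzebruch and Cheeger--Gromov}, Geom. Topol. 7 (2003).

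\bibitem[Da]{Da} X.~Dai, \emph{Adiabatic limits, nonmultiplicativity of signature, and Leray spectral sequence}, J. Amer. Math. Soc. 4 (1991).

\bibitem[ERW]{ERW} J.~Ebert and O.~Randal-Williams, \emph{Generalised Miller--Morita--Mumford classes for block bundles and topological bundles}, Algebr. Geom. Topol. 14 (2014).

\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. 802 (2023).

\bibitem[HJ]{HJ} W.~C. Hsiang and B.~Jahren, \emph{A note on the homotopy groups of the diffeomorphism groups of spherical space forms}, in: Lecture Notes in Math. 967, Springer, 1982.

\bibitem[HSS]{HSS} B.~Hanke, T.~Schick and W.~Steimle, \emph{The space of metrics of positive scalar curvature}, Publ. Math. IH\'ES 120 (2014).

\bibitem[Ig]{Ig} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory 2 (1988).

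\bibitem[KK]{KK} M.~Krannich and A.~Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spheres}, preprint, 2025. (Title and statement are quoted from memory.)

\bibitem[KRW]{KRW} A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. 38 (2025).

\bibitem[KS]{KS} R.~Kirby and L.~Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

\bibitem[Qu]{Qu} F.~Quinn, \emph{A geometric formulation of surgery}, in: Topology of manifolds, Markham, 1970.

\bibitem[Ra]{Ra} A.~Ranicki, \emph{The algebraic theory of surgery I, II}, Proc. London Math. Soc. 40 (1980).

\bibitem[Wa]{Wa} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc., 1999.

\bibitem[Wat]{Wat} T.~Watanabe, \emph{On Kontsevich's characteristic classes for higher-dimensional sphere bundles II}, J. Topol. 2 (2009).

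\bibitem[Wb]{Wb} S.~Weinberger, \emph{Higher $\rho$-invariants}, Contemp. Math. 231 (1999).

\bibitem[We]{We} M.~Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. 25 (2021).

\bibitem[WW]{WW} M.~Weiss and B.~Williams, \emph{Automorphisms of manifolds}, in: Surveys on surgery theory, Vol.~2, Ann. of Math. Studies 149, Princeton, 2001.

\end{thebibliography}

\end{document}
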